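\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}{\mathfrak p}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Av}{\operatorname*{Av}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Isogenies between reductions of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the isogenies of multiplier $n$ between the reductions of two non-isogenous principally polarized abelian varieties of dimension $g\geq 3$, over all good primes not dividing $n$. We obtain an asymptotic formula with a power saving, valid for every $n$, which gives a strong analogue of the theorem of Bugeaud, Corvaja and Zannier for modular equations.
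\end{abstract}

\begin{para}\label{intro}
Let $A$ and $B$ be principally polarized abelian varieties of dimension $g$ over a number field $K$, not isogenous over $\bar K$. We enlarge $K$ so that their $12$-torsion points are rational, and we put $d=g(g+1)/2$.

An \emph{$n$-isogeny} is an isogeny which pulls back the polarization of its target to $n$ times that of its source. Let $N(n)$ be the number of maximal isotropic subgroups of $A[n]$, which is the degree of the $n$-th Hecke correspondence. Call a prime $\p$ of $K$ good if $A$ and $B$ have good reduction there. For such $\p$ and $j\geq1$, let $I_n(\p,j)$ be the number of $n$-isogenies $A\to B$ over $R_{\p,j}=O_\p^{\rm ur}/\p^j$. Our subject is the arithmetic intersection number
$$I(n)=\sum_{\p\ {\rm good},\ \p\nmid n}\ \sum_{j\geq1}I_n(\p,j)\log\Nm\p .$$

For $g=1$, the Hecke correspondence is a divisor, and $I(n)$ is a part of a height which has size $N(n)\log n$ for squarefree $n$ (Autissier \cite{Au}). From this Charles \cite{Ch} deduced that $A$ and $B$ become isogenous modulo infinitely many primes.

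For $g\geq2$, the correspondence has codimension $d$, and $I(n)$ is the logarithm of a generalized greatest common divisor in the sense of Silverman \cite{Si}. The estimate of Faltings \cite{Fa} for heights under isogeny gives $I(n)\ll N(n)\log n$. (For heights of Hecke correspondences, see also \cite{BBDU}.) The theorem of Bugeaud, Corvaja and Zannier \cite{BCZ} on $\gcd(a^n-1,b^n-1)$ raises the problem of showing that $I(n)=o(N(n)\log n)$. We know of no earlier improvement of the trivial bound.

We solve this problem for $g\geq3$. Theorem \ref{main} says that for some $\delta>0$,
$$I(n)=N(n)\bigl(c(n)+O(n^{-\delta})\bigr),$$
where $c(n)$ is an explicit bounded function to which only supersingular primes contribute. No assumption is made on $n$, on endomorphisms, or on Galois images. Supersingular primes play a similar role in the work of Campagna and Dill \cite{CD} on class polynomials.

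The proof cuts an isogeny in the middle. We construct a modular form which vanishes at the midpoints coming from $B$, and evaluate it at the midpoints coming from $A$ (section \ref{heights}). It cannot vanish to high order at many of the latter, since they are equidistributed (sections \ref{hecke} and \ref{zeros}). If $n$ is a prime, there is no principally polarized midpoint, and we use a polarization of type $(1,\dots,1,n)$. Auxiliary sections were used to bound greatest common divisors by Garc\'ia-Fritz and Pasten \cite{GP}, and along orbits of rational maps by Matsuzawa \cite{Ma}. The passage from matrix coefficients to equidistribution follows Clozel, Oh and Ullmo \cite{COU}.

From now on $g\geq3$ and $n\geq2$. Implied constants may depend on $A$, $B$, $K$ and $\ep$, but not on $n$, $\p$, $j$ unless this is indicated.
\end{para}

\section{Hecke operators}\label{hecke}

\begin{para}\label{types}
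In this section we count isogenies over one Artinian ring. The implied constants here depend only on $g$ and $\ep$. Let $G=\mathrm{GSp}_{2g}$ and $\Sp=\Sp_{2g}$.

In suitable symplectic bases, an $n$-isogeny is diagonal with entries
$$a_1\mid\dots\mid a_g\mid n/a_g\mid\dots\mid n/a_1 .$$
This shows that if $n=n_1n_2$, every $n$-isogeny is an $n_1$-isogeny followed by an $n_2$-isogeny. There are $O(n^\ep)$ types $(a_i)$. Put $m_i=n/a_i^2$. By the formula for the degree of a double coset, the number of kernels of a given type is at least $\prod_i m_i^{g+1-i}$, and at most $O(n^\ep)$ times this product. Hence
\begin{equation}\label{degree}
n^d\leq N(n)\ll n^{d+\ep}.
\end{equation}
\end{para}

\begin{para}\label{oh}
We use the theorem of Oh \cite[Theorem 1.1]{Oh} for the system of positive long roots. Consider a unitary representation of $G(\Q_\ell)$ with no nonzero $\Sp(\Q_\ell)$-fixed vector, and unit vectors $v,v'$ fixed by $G(\Z_\ell)$. Let $u$ lie in the double coset of a diagonal matrix on which these roots have valuations $b_1,\dots,b_g\geq0$. Then
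\begin{equation}\label{coefficient}
|\langle uv,v'\rangle|\leq\prod_{i=1}^g(1+b_i)\ell^{-b_i/2}.
\end{equation}

Now take a unitary representation of $G(\A_f)$ which has no nonzero $\Sp(\Q_\ell)$-fixed vector for any $\ell$. Let $T_n$ be the operator on $G(\hat\Z)$-fixed vectors which averages over the $N(n)$ kernels. The average over one type is a product of local operators, so its norm is $\ll n^\ep\prod_i m_i^{-1/2}$. Weighting the types as in \ref{types}, we get
\begin{equation}\label{gap}
\|T_n\|\ll n^{-g/2+\ep}.
\end{equation}
The same holds for $G(\A_f^p)$ if $p\nmid n$.
\end{para}

\begin{para}
Let $R=R_{\p,j}$, of residue characteristic $p$, and let $P,Q$ be principally polarized abelian schemes of dimension $g$ over $R$. Isomorphisms always preserve polarizations. The orders of automorphism groups are bounded in terms of $g$.

The \emph{class} of $Q$ is the set of isomorphism classes of those $Q'$ which are linked to $Q$ by a prime-to-$p$ quasi-isogeny of multiplier $1$. Its \emph{mass} is
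$$m(Q)=\sum_{Q'}|\Aut Q'|^{-1}\in(0,\infty].$$
If $p\nmid n$, all quotients of $P$ by $n$-isogenies lie in one class. We put $c_n(P,Q)=1/m(Q)$ if this is the class of $Q$, and $c_n(P,Q)=0$ otherwise. Let $I_n(P,Q)$ be the number of $n$-isogenies $P\to Q$.
\end{para}

\begin{prop}\label{local}
The mass $m(Q)$ is finite if and only if the special fiber of $Q$ is supersingular. For $p\nmid n$, we have
$$I_n(P,Q)/N(n)=c_n(P,Q)+O(n^{-g/2+\ep}).$$
\end{prop}

\begin{proof}
Let $\Gamma$ be the group of prime-to-$p$ self-quasi-isogenies of $Q$ which preserve the polarization up to a rational factor. It is discrete in $G(\A_f^p)$. Put $H=L^2(\Gamma\backslash G(\A_f^p))$. The set $\Gamma\backslash G(\A^p_f)/G(\hat\Z^p)$ consists of the $Q'$ linked to $Q$ by a prime-to-$p$ quasi-isogeny with some rational multiplier. The point $Q'$ has measure $|\Aut Q'|^{-1}$, and the classes come from the orbits of $\Sp(\A^p_f)$. We may assume that $P$ belongs to this set, since otherwise $I_n=c_n=0$.

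Suppose that the special fiber is not supersingular. By \cite[Proposition 1]{Chai}, the $\ell$-power Hecke orbit of each $Q'$ is infinite for each $\ell\neq p$. Hence $m(Q)=\infty$. Moreover $H$ has no nonzero $\Sp(\Q_\ell)$-fixed vector. Indeed, such a vector could be chosen fixed by a compact open subgroup. It would be a square summable function on a discrete set whose points have measure bounded below, and it would be constant on orbits which are all infinite.

Suppose that the special fiber is supersingular. Its self-quasi-isogenies of multiplier $1$ are the rational points of a form $G'$ of $\Sp$, which is compact at infinity and split away from $p$. A fixed power of $p$ times any endomorphism lifts to $R$ \cite[Lemma 1.1.3]{Ka}. So $\Gamma$ contains the intersection of $G'(\Q)$ with an open subgroup of $G'(\Q_p)$. Hence $m(Q)$ is finite. By strong approximation for $G'$, a vector of $H$ fixed by one $\Sp(\Q_\ell)$ is fixed by $\Sp(\A_f^p)$.

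Let $\varphi$ be $|\Aut Q|$ times the characteristic function of the point $Q$. Then $I_n(P,Q)/N(n)=(T_n\varphi)(P)$. Let $\varphi_0$ be $1/m(Q)$ times the characteristic function of the class of $Q$. In both cases $\varphi_0$ is the projection of $\varphi$ to the $\Sp(\A_f^p)$-fixed vectors, and \eqref{gap} applies to $\varphi-\varphi_0$. We have $(T_n\varphi_0)(P)=c_n(P,Q)$. Since $\|\varphi\|$ and the norm of evaluation at $P$ are bounded, the formula follows.
\end{proof}

\section{Zeros of modular forms}\label{zeros}

\begin{para}\label{split}
In this section we define the midpoints of an isogeny, and bound the vanishing of a modular form at them. Fix $\bar K\subset\C$, and let $\cA_g$ be the moduli stack of principally polarized abelian varieties.

We consider factorizations $n=n_1n_2$ of two kinds. For each we define a moduli stack $X$ over $\Z[1/n]$, the \emph{sources} of a point $A'$ of $\cA_g$ (which are points of $X$), and the $k$ \emph{children} of a point $P$ of $X$ (which are points of $\cA_g$).

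\medskip
(a) Assume $n_2\geq2$ and $n_1\geq n_2^{d+1}$. Let $X=\cA_g$. The sources of $A'$ are its quotients by $n_1$-isogenies. The children of $P$ are its quotients by $n_2$-isogenies. Thus $k=N(n_2)$.

\medskip
(b) Assume that $n_2=\ell$ is a prime. Let $X$ be the moduli stack for polarizations of type $(1,\dots,1,\ell)$. A source of $A'$ is obtained by choosing an $n_1$-isogeny $A'\to A''$ and an isotropic subspace $C\subset A''[\ell]$ of dimension $g-1$. It is $A''/C$, with the polarization whose pull back is $\ell$ times that of $A''$. The children of $P$ are its quotients by the subgroups of order $\ell$ in the kernel of its polarization. Thus $k=\ell+1$.

\medskip
Sources and children are indexed by the kernels chosen, so they are counted with multiplicity. In both cases, a uniformly chosen child of a uniformly chosen source is the result of a uniformly chosen $n_1$-isogeny followed by a uniformly chosen $n_2$-isogeny.

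Let $Y$ be the stack of points of $X$ with a chosen child. It is finite \'etale over $X$, of degree $k$. It is also finite \'etale over $\cA_g$, of some degree $e$. The $e$ points of $Y$ over $B$, regarded as points of $X$, are called the \emph{targets}.

The space $X(\C)$ is a quotient of the Siegel upper half space $\mathfrak H_g$. For a fixed invariant metric on $\mathfrak H_g$, we have
\begin{equation}\label{volume}
e\cdot\vol\cA_g(\C)=k\cdot\vol X(\C).
\end{equation}
Normalize the invariant measures on $X(\C)$ and $\cA_g(\C)$ to have total mass $1$. Let $S:L^2(X(\C))\to L^2(\cA_g(\C))$ be the average over sources.
\end{para}

\begin{lem}\label{source}
On functions of mean zero, $\|S\|\ll n_1^{-1}$ in case {\rm(a)}, and $\|S\|\ll\ell^{-1}$ in case {\rm(b)}.
\end{lem}

\begin{proof}
In $L^2(G(\Q)\backslash G(\A)/\mathbb R_{>0})$, the functions of mean zero on either space are orthogonal to the $\Sp(\A)$-fixed vectors. By strong approximation, \ref{oh} applies to the orthogonal complement of these vectors. Case (a) is then \eqref{gap}.

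In case (b) we may omit the first step $T_{n_1}$, whose norm is at most $1$. Let $\Lambda_0=\hat\Z^{2g}$, and let $\Lambda\supset\Lambda_0$ correspond to one choice of $C$. Let $U$ and $U_0$ be their stabilizers in $G(\A_f)$. Then $S$ is the orthogonal projection from $U$-fixed vectors to $U_0$-fixed vectors. So $\|S\|^2$ is at most the supremum of $\int_U\langle uv,v\rangle\,du$ over $U_0$-fixed unit vectors $v$ in the above complement, where $U$ has mass $1$.

The lattices $u\Lambda_0$ correspond to the Lagrangian subspaces of $\Lambda/\Lambda^\vee\cong\mathbb F_\ell^{2g-2}$, and are uniformly distributed among them. If the subspace of $u\Lambda_0$ meets that of $\Lambda_0$ in codimension $i$, then \eqref{coefficient} gives $|\langle uv,v\rangle|\leq(3/\ell)^i$. Since $g-1\geq2$, the value $i=0$ has probability $O(\ell^{-3})$, and the value $i=1$ has probability $O(\ell^{-1})$. Hence the integral is $O(\ell^{-2})$.
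\end{proof}

\begin{prop}\label{zero}
Let $M\geq1$, and let $f$ be a nonzero modular form on $X_\C$ of weight $D\ll k^{1/d}M$. The proportion of the sources of $A$ at which $f$ vanishes to order at least $M/2$ is $O(n_2^{-1/(2d)})$.
\end{prop}

\begin{proof}
Call this proportion $\beta$. Let $0<\rho\leq1$, and let $Z_\rho\subset X(\C)$ be the $\rho$-neighborhood of the set of points where $f$ has order at least $M/2$.

Let $\sigma$ be the volume measure of the divisor of $f$, with multiplicities. By proportionality \cite{Mu}, its total mass on $X(\C)$ is $\ll D\vol X(\C)$. If $z\in\mathfrak H_g$ lies over $Z_\rho$, Lelong's inequality shows that the ball of radius $2\rho$ about $z$ has $\sigma$-mass $\gg M\rho^{2d-2}$. By unfolding, the mean over $X(\C)$ of the $\sigma$-mass of this ball is $\ll D\rho^{2d}$. So the normalized measure $\alpha$ of $Z_\rho$ satisfies $\alpha\ll k^{1/d}\rho^2$.

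Sources are given by isometries of $\mathfrak H_g$. Hence $S1_{Z_\rho}\geq\beta$ on the ball of radius $\rho$ about $A$ in $\cA_g(\C)$, which has measure $\gg\rho^{2d}$. Let $\eta$ be the norm of $S$ on functions of mean zero. Since $\|S1_{Z_\rho}-\alpha\|\leq\eta$, we get
$$\beta\ll k^{1/d}\rho^2+\eta\rho^{-d}.$$
We now use Lemma \ref{source}. In case (a), take $\rho=1/n_2$. This gives $\beta\ll n_2^{-1+\ep}+n_2^d/n_1\ll n_2^{-1+\ep}$. In case (b), take $\rho=\ell^{-3/(4d)}$. This gives $\beta\ll\ell^{-1/(2d)}+\ell^{-1/4}$.
\end{proof}

\section{Heights of modular forms}\label{heights}

\begin{para}\label{coordinates}
In this section we bound the primes at which a source meets a target. We allow $A$ and $B$ to be isogenous, except in Proposition \ref{meet} (2).

Take $\nu=3$ or $4$, and regard $A$ and $B$ as $K$-points of the moduli scheme of level $\nu$. At each of them, choose local parameters $t=(t_1,\dots,t_d)$ and a local generator $\omega$ of the Hodge line bundle. Let $\cE$ denote the universal abelian scheme near either point.

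Choose a finite set $\Sigma$ of places of $K$ which contains the infinite places, the places over $\nu$, and the primes which are not good. We require that for $\p\notin\Sigma$, the completion of the moduli scheme along either section is $\operatorname{Spf}O_\p[[t]]$ and $\omega$ is a generator on it. Any one good prime can be kept outside $\Sigma$ by a suitable choice of $\nu,t,\omega$. Hence finitely many choices cover all good primes. We fix one choice.

Fix also modular forms $F_1,\dots,F_a$ on $\cA_g$ over $\Z$ which generate the ring of modular forms over $\Q$. We identify Hodge line bundles of isogenous abelian varieties by pull back. Absolute values $|\ |_w$ of $\bar K$ extend the usual ones of $\Q$. For a constant $c$, put
$$\theta_w=n^{-c}\ \text{ if $w$ lies over $\Sigma$},\qquad\theta_w=|n|_w^c\ \text{ otherwise}.$$
The sum of the $\log\theta_w^{-1}$, with the weights of the product formula, is $O(\log n)$.
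\end{para}

\begin{lem}\label{radius}
For a large constant $c$ independent of $n$, the following hold over the polydisc $\max_i|t_i|_w<\theta_w$, for every $w$.

{\rm(1)} The covering $\cE[n^2]$ is trivial.

{\rm(2)} Let $\cE\to\cE'$ be an $n'$-isogeny with $n'\mid n^2$, and let $F$ be a monomial in the $F_i$, of weight $D$. Then $|F(\cE')/\omega^D|_w\leq\theta_w^{-D}$.
\end{lem}

\begin{proof}
(1) This is clear at infinite places. At a finite place, we extend a point of $\cE[n^2]$ over $t=0$ to some section $x(t)$. It suffices to write $n^2x=n^2y$ for a section $y$ with $y(0)=0$, for then $x-y$ is a torsion section through the given point.

If $w$ is not over $\Sigma$, we can take $x$ integral, by smoothness. Then $n^2x$ is a point of the formal group whose coordinates are integral power series without constant term. Multiplication by $n^2$ is given by integral power series with linear term $n^2$. Its inverse therefore converges on the open polydisc of radius $|n|_w^4$. So $c\geq4$ suffices.

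If $w$ is over $\Sigma$, work over a fixed small closed polydisc, and use the distance given by a projective embedding of $\cE$. Since $\cE$ is smooth and quasi-compact over the polydisc, $x$ can be chosen with radius of convergence and Lipschitz constant independent of $x(0)$. The addition map is also Lipschitz. The section $n^2x$ is obtained by $O(\log n)$ additions, so its distance from the zero section is at most $n^{O(1)}\max_i|t_i|_w$. On a fixed neighborhood of the zero section, the logarithm identifies $\cE$ with a bundle of additive polydiscs. As $|n|_w\geq1/n$, we can divide $n^2x$ by $n^2$ there if $c$ is large.

(2) At a finite place, $F$ is integral on semi-abelian schemes \cite[Chapter V]{FC}, and an isogeny extends to semistable models. Hence $F(\cE')$ is integral for the semistable differentials of $\cE$. The norm of $\omega$ for this integral structure is $1$ outside $\Sigma$, and is bounded below near $t=0$ at the places over $\Sigma$.

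At an infinite place, the period matrix $\tau$ of $\cE$ stays in a fixed compact set. We can represent the isogeny by a block upper triangular integral matrix $\gamma$ with entries $n^{O(1)}$. The least eigenvalue of $\operatorname{Im}\gamma\tau$ is then at least $n^{-O(1)}$. By the moderate growth of modular forms, $F_i(\gamma\tau)$ is bounded by $n^{O(1)}$. So is the factor of automorphy.
\end{proof}

\begin{para}\label{basis}
We increase $c$, so that (1) holds on a strictly larger polydisc whenever $\theta_w<1$. Let $L=K(A[n^2],B[n^2])$.

A source $s$ of $A$ is a quotient of $A$. A target $u$, given by $P\to B$, is a quotient of $B$ through the isogeny $B\to P$ whose composite with $P\to B$ is $n_2$. These quotients extend to quotients of $\cE$ over $L[[t]]$. Evaluating a modular form $f$ of weight $D$ on $X_L$ and dividing by $\omega^D$, we obtain power series $f_s,f_u\in L[[t]]$.

The ring of modular forms on $Y_\Q$ is a finite module over the ring of modular forms on $\cA_g$. Choose homogeneous generators $b$ which are integral over $\Z[1/n]$. The trace from $Y$ to $X$ is surjective over $\Q$. Hence the forms of weight $D$ on $X$ have a basis consisting of elements $\operatorname{Tr}(Fb)$, with $F$ a monomial in the $F_i$.

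For such a basis element $f$, Lemma \ref{radius} and Cauchy's inequality give
\begin{equation}\label{cauchy}
|\text{coefficient of $t^\alpha$ in $f_s$ or $f_u$}|_w\leq\gamma_w\,\theta_w^{-D-|\alpha|}.
\end{equation}
The factor $\gamma_w$ accounts for the finitely many $b$ and for the $k$ terms of the trace. It may depend on $n$, but it does not depend on $D$ or $\alpha$, and it is $1$ when $\theta_w=1$.
\end{para}

\begin{para}
Let $\Omega$ be the set of pairs $R=(w,j)$, where $j\geq1$ and $w$ is a place of $L$ over a prime $\p\notin\Sigma$ with $\p\nmid n$. Such a place is unramified over $K$. We embed $L_w$ in the maximal unramified extension of $K_\p$, and write $R$ also for $R_{\p,j}$. Give $R$ the weight
$$\mu(R)=[L:K]^{-1}\log\Nm w .$$
The weights over a given $(\p,j)$ add up to $\log\Nm\p$.

For a source $s$ of $A$, let $r(s,R)$ be the number of its children which are isomorphic to $B$ over $R$. If $r(s,R)\geq1$, then $s$ is isomorphic over $R$ to a target, because $Y\to\cA_g$ is finite \'etale.
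\end{para}

\begin{prop}\label{meet}
{\rm(1)} For all sources $s$ of $A$ outside a set of proportion $O(n_2^{-1/(2d)})$, we have
$$\mu\{R\in\Omega:r(s,R)\geq1\}\ll k^{1/d}\log n .$$

{\rm(2)} If $A$ and $B$ are not isogenous, then for every source $s$,
$$\sum_{R\in\Omega}\mu(R)\,r(s,R)\ll k\log n .$$
\end{prop}

\begin{proof}
(1) We keep $n$ fixed, and let $M$ tend to infinity through sufficiently divisible integers. Put $D=hM$ for a positive integer $h$. By \cite{Mu} and \eqref{volume}, the dimension $J$ of the space of forms of weight $D$ on $X$ is asymptotic to $c_0(e/k)D^d$, where $c_0>0$ depends only on $g$. Take $h=\lceil(3k/c_0)^{1/d}\rceil$. Then $J\geq2eM^d$ for large $M$.

Vanishing to order $M$ at all targets imposes at most $eM^d$ linear equations over $L$. We use the basis of \ref{basis} and the bound \eqref{cauchy}. Siegel's lemma \cite{BV} gives a nonzero solution $f$ whose coordinate vector $\xi\in L^J$ has logarithmic projective height
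$$O(D\log n)+O_n(\log D).$$
By Proposition \ref{zero}, for all $s$ outside a set of the stated proportion, $f_s$ has a nonzero coefficient $z$ in some degree less than $M/2$.

At every place we have $|z|_w\leq\|\xi\|_w\gamma_w\theta_w^{-2D}$, with an extra factor $J$ if $w$ is infinite. Here $\|\ \|_w$ is the maximum norm.

Suppose now that $s$ is isomorphic to a target $u$ over $R=(w,j)$. Let $O$ be the completion of $O_\p^{\rm ur}$, and let $\varpi$ be a uniformizer. The families which define $f_s$ and $f_u$ are universal deformations of their polarized special fibers, since they are obtained from $\cE$ by isogenies of degree prime to $\p$. The isomorphism over $R$ therefore gives an automorphism $t\mapsto\phi(t)$ of $O[[t]]$ such that
$$\phi(0)\equiv0\bmod\varpi^j,\qquad f_s=(\text{a unit of }O[[t]])\cdot(f_u\circ\phi).$$
The series $f_u$ has order at least $M$, and its coefficients are bounded by $\|\xi\|_w$. The components of $\phi$ lie in the ideal $(\varpi^j,t)$. Hence
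$$|z|_w\leq\|\xi\|_w\,|\varpi|_w^{jM/2}.$$
The product formula for $z$ now gives
$$M\cdot\mu\{R:r(s,R)\geq1\}\ll D\log n+O_n(\log D).$$
For $M$ large in terms of $n$, the last term is at most $D$. Since $D/M\ll k^{1/d}$, this proves (1).

(2) The monomials of some fixed weight embed the coarse space of $\cA_g$ in a projective space. A child $Q$ of $s$ is not isomorphic to $B$ over $\bar K$. So there are two such monomials $F,F'$ with
$$z=F(Q)F'(B)-F'(Q)F(B)\neq0,$$
where the values are taken with respect to the generators $\omega$. If $Q\cong B$ over $(w,j)$, then $z\equiv0\bmod\varpi^j$. By Lemma \ref{radius} (2) at $t=0$ and the product formula, these pairs have total weight $O(\log n)$. We sum over the $k$ children.
\end{proof}

\section{The number of isogenies}

\begin{para}
We return to the setting of \ref{intro}. For a good prime $\p$, write $m(\p,j)$ and $c_n(\p,j)$ for $m(B)$ and $c_n(A,B)$ over $R_{\p,j}$. Thus $0\leq c_n(\p,j)\leq1/m(\p,j)$, and $c_n(\p,j)=0$ unless $A$ and $B$ are supersingular at $\p$. Put
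$$c(n)=\sum_{\p\nmid n}\sum_{j\geq1}c_n(\p,j)\log\Nm\p .$$
Here and below, $\p$ ranges over good primes. Let $\mathfrak a_n=\prod_{\p\nmid n}\p^{j(\p)}$, where $j(\p)$ is the number of $j$ with $I_n(\p,j)\neq0$. This is the largest modulus, supported on these primes, to which $A$ and $B$ are $n$-isogenous.
\end{para}

\begin{thm}\label{main}
Let $g\geq3$, and assume that $A$ and $B$ are not isogenous over $\bar K$. Let $0<\delta<1/(4d(d+2))$. Then $c(n)$ is bounded, and
$$\sum_{\p\nmid n}\sum_{j\geq1}\Bigl|\frac{I_n(\p,j)}{N(n)}-c_n(\p,j)\Bigr|\log\Nm\p\ll_\delta n^{-\delta}.$$
In particular, $I(n)=N(n)(c(n)+O(n^{-\delta}))$. Moreover $\log\Nm\mathfrak a_n\ll_\delta N(n)n^{-\delta}$.
\end{thm}

We treat separately the pairs $(\p,j)$ of small mass and those of large mass. By \ref{coordinates}, it is enough to prove each of the next two statements for the primes outside $\Sigma$.

\begin{lem}\label{small}
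For $x\geq2$, we have $\displaystyle\sum_{m(\p,j)\leq x}\log\Nm\p\ll x^{2/g+\ep}$.
\end{lem}

\begin{proof}
We apply section \ref{heights} to the pair $(B,B)$. Let $n_2$ be an even power of the prime dividing $\nu$, and let $n_1=n_2^{d+1}$. We are in case (a), and no prime outside $\Sigma$ divides $n_1n_2$.

Since $n_1$ and $n_2$ are squares, every source $s$ and all its children lie in the class of $B$ over every $R$. So $c_{n_2}(s,B)\geq1/x$ whenever the mass is at most $x$. Choose $n_2\ll x^{2/g+\ep}$ so large that the error in Proposition \ref{local} is less than $1/x$, and the exceptional proportion in Proposition \ref{meet} (1) is less than $1$.

Then $r(s,R)\geq1$ for every source $s$ and every $R$ of mass at most $x$. For one source which is not exceptional, Proposition \ref{meet} (1) bounds the weight of these $R$ by $O(N(n_2)^{1/d}\log n_2)=O(n_2^{1+\ep})$.
\end{proof}

\begin{prop}\label{large}
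Under the hypotheses of Theorem \ref{main},
$$\sum_{\p\nmid n,\ m(\p,j)\geq n}I_n(\p,j)\log\Nm\p\ll_\delta N(n)n^{-\delta}.$$
\end{prop}

\begin{proof}
Put $\kappa=1/(2d+4)$. If $n$ has a prime factor $\ell\geq n^\kappa$, we use case (b) of \ref{split} with $n_2=\ell$. Otherwise $n$ has a divisor $n_2$ with $n^\kappa\leq n_2\leq n^{2\kappa}$, and we use case (a).

Let $\Omega'\subset\Omega$ be the set of pairs of mass at least $n$, and let $\Av_s$ be the average over the sources of $A$. Every $n$-isogeny factors as in \ref{types}. So for $R$ over $(\p,j)$,
$$I_n(\p,j)\ll N(n_1)N(n_2)\,k^{-1}\Av_s r(s,R).$$
By \eqref{degree}, $N(n_1)N(n_2)\ll n^\ep N(n)$. As $\delta<\kappa/(2d)$, it suffices to prove
\begin{equation}\label{goal}
k^{-1}\Av_s\sum_{R\in\Omega'}\mu(R)\,r(s,R)\ll n_2^{-1/(2d)}\log n .
\end{equation}

Consider case (a). By Proposition \ref{meet} (2), the sources which are exceptional in Proposition \ref{meet} (1) contribute at most the right side of \eqref{goal}. For $R\in\Omega'$, Proposition \ref{local} gives
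$$r(s,R)/k\ll n^{-1}+n_2^{-g/2+\ep}\ll n_2^{-3/2+\ep}.$$
So the other sources contribute
$$\ll n_2^{-3/2+\ep}k^{1/d}\log n\ll n_2^{-1/2+2\ep}\log n .$$

Consider case (b). Here $r(s,R)$ may be large for an individual source, so we use a second moment. Fix $R\in\Omega'$ and the first step $A\to A''$. Let $\mathcal I$ be the set of Lagrangian subspaces of $A''[\ell]$ whose quotient is isomorphic to $B$ over $R$. By Proposition \ref{local}, its density $\alpha=|\mathcal I|/N(\ell)$ is $O(1/\ell)$. For the source given by $C$, the number $r_C=r(s,R)$ counts the members of $\mathcal I$ which contain $C$.

Write $[i]=(\ell^i-1)/(\ell-1)$. Each Lagrangian contains $[g]$ subspaces $C$, so $\sum_Cr_C=[g]\,|\mathcal I|$. Let $W$ be the adjacency operator of the graph in which two Lagrangians are joined if they meet in dimension $g-1$. This dual polar graph is connected, and its eigenvalues are $\ell[g-i]-[i]$ for $0\leq i\leq g$ \cite[Theorem 9.4.3]{BCN}. The eigenvalue on constants is $\ell[g]$, and the others are less than $[g]$. Therefore
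$$\sum_Cr_C^2=\langle([g]+W)1_{\mathcal I},1_{\mathcal I}\rangle\leq\bigl((\ell+1)\alpha+2\bigr)[g]\,|\mathcal I|\ll\sum_Cr_C .$$
By the Cauchy--Schwarz inequality, $\sum_Cr_C\ll|\{C:r_C\geq1\}|$. Hence the left side of \eqref{goal} is
$$\ll k^{-1}\Av_s\mu\{R\in\Omega:r(s,R)\geq1\}\ll\bigl(\ell^{1/d-1}+\ell^{-1/(2d)}\bigr)\log n .$$
In the last step we used Proposition \ref{meet} (2) for the exceptional sources, and Proposition \ref{meet} (1) for the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $2/g\leq2/3$, Lemma \ref{small} and a dyadic decomposition show that $\sum_{\p,j}m(\p,j)^{-1}\log\Nm\p$ converges. Hence $c(n)$ is bounded. They also show that the terms of mass at least $n$ in this series have sum $O(n^{-1/3+\ep})$. Together with Proposition \ref{large}, this gives the required estimate for the pairs of mass at least $n$.

The pairs of mass less than $n$ have total weight $O(n^{2/3+\ep})$. At each of them the error is $O(n^{-3/2+\ep})$ by Proposition \ref{local}. This proves the displayed estimate.

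Finally, $\log\Nm\mathfrak a_n$ is at most the weight of the pairs of mass less than $n$ plus the sum in Proposition \ref{large}.
\end{proof}

\begin{para}
We have not treated the bad primes and the primes dividing $n$, nor the analogous problem in which the point $B$ is replaced by a subvariety of codimension at least two. The case $g=2$ also remains open. There the bound \eqref{gap} saves a factor $n_2$ which is exactly lost in Siegel's lemma, and Lemma \ref{source} (b) is weaker. We expect the same answer.
\end{para}

\begin{conj}
For non-isogenous principally polarized abelian surfaces $A$ and $B$, the function $c(n)$ is bounded, and $I(n)=N(n)(c(n)+O(n^{-\delta}))$ for some $\delta>0$.
\end{conj}

\begin{thebibliography}{99}

\bibitem{Au} P. Autissier, Hauteur des correspondances de Hecke, Bull. Soc. Math. France 131 (2003).

\bibitem{BBDU} G. Baldi, G. Binyamini, C. Daw, D. Urbanik, On the likelihood of likely intersections, arXiv:2612.07478.

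\bibitem{BV} E. Bombieri, J. Vaaler, On Siegel's lemma, Invent. Math. 73 (1983).

\bibitem{BCN} A. E. Brouwer, A. M. Cohen, A. Neumaier, Distance-regular graphs, Springer (1989).

\bibitem{BCZ} Y. Bugeaud, P. Corvaja, U. Zannier, An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$, Math. Z. 243 (2003).

\bibitem{CD} F. Campagna, G. A. Dill, Around the support problem for Hilbert class polynomials, preprint (2022).

\bibitem{Chai} C.-L. Chai, Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli, Invent. Math. 121 (1995).

\bibitem{Ch} F. Charles, Exceptional isogenies between reductions of pairs of elliptic curves, Duke Math. J. 167 (2018).

\bibitem{COU} L. Clozel, H. Oh, E. Ullmo, Hecke operators and equidistribution of Hecke points, Invent. Math. 144 (2001).

\bibitem{Fa} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, Invent. Math. 73 (1983).

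\bibitem{FC} G. Faltings, C.-L. Chai, Degeneration of abelian varieties, Springer (1990).

\bibitem{GP} N. Garc\'ia-Fritz, H. Pasten, A criterion for nondensity of integral points, Bull. London Math. Soc. 56 (2024).

\bibitem{Ka} N. Katz, Serre--Tate local moduli, in Surfaces alg\'ebriques, Lecture Notes in Math. 868 (1981).

\bibitem{Ma} Y. Matsuzawa, Growth of generalized greatest common divisors along orbits of self-rational maps on projective varieties, preprint (2025).

\bibitem{Mu} D. Mumford, Hirzebruch's proportionality theorem in the non-compact case, Invent. Math. 42 (1977).

\bibitem{Oh} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, Duke Math. J. 113 (2002).

\bibitem{Si} J. H. Silverman, Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups, Monatsh. Math. 145 (2005).

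\end{thebibliography}

\end{document}
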